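\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[noend]{algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\err}{\mathrm{err}}

\begin{document}
\title{Polar Sort: A Deterministic Data-Oblivious Sorting Algorithm\\
Using Fewer Than $7.5\,n\log n$ Comparisons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We present \emph{Polar Sort}, a sorting network that can be constructed deterministically in polynomial time and has fewer than $7.5\,n\log_2 n$ comparators for all sufficiently large $n$. Goodrich's Zig-zag Sort has $19\,600\,n\log_2 n$ comparators in its constructive form, and the best previous bound we know of, constructive or not, is the $915\,n\log_2 n$ that follows from Chv\'atal's version of the AKS network. Our bound is within a factor of $7$ of the known lower bound. The same tools show, non-constructively, that there are sorting networks of depth less than $72\log_2 n$ for all large $n$, improving Chv\'atal's $1830\log_2 n$. Both results replace $\epsilon$-halvers with a circuit that we call a \emph{polarizer}. It makes groups of wires nearly constant on every binary input, after which a network designed for random inputs can put the groups in order.
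\end{abstract}

\section{Introduction}
A \emph{sorting network} is a fixed sequence of compare-exchange operations, or \emph{comparators}, that sorts every input of a given length, $n$. It is thus a deterministic \emph{data-oblivious} sorting algorithm: the cells it touches do not depend on the keys. Its \emph{size} is the number of comparators, and its \emph{depth} is the number of parallel steps needed to perform them. Throughout, $\log$ has base $2$.

Batcher's networks~\cite{batcher} have size $O(n\log^2 n)$. Ajtai, Koml\'os, and Szemer\'edi~\cite{aks} achieved depth $O(\log n)$, and hence size $O(n\log n)$, with a very large constant factor. Paterson~\cite{paterson} reduced the depth to about $6100\log n$, and Seiferas~\cite{seiferas} simplified the analysis. Chv\'atal~\cite{chvatal} obtained depth $1830\log n$ for $n\ge 2^{78}$, which gives size $915\,n\log n$. The bounds of Paterson and Chv\'atal are non-constructive. Goodrich's sequential Zig-zag Sort~\cite{goodrich} has size $19\,600\,n\log n$ with explicit expanders and $2700\,n\log n$ with random ones. We know of no proof of smaller constants than these.

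The lower bounds are far smaller. Kahale {\it et al.}~\cite{kahale} showed that size $(1.12-o(1))\,n\log n$ and depth about $3.27\log n$ are necessary. Small constants are also known to suffice for \emph{most} inputs: Leighton and Plaxton~\cite{lp} used the butterfly tournament to sort almost all permutations in depth about $7.44\log n$.

In this paper, we show that a single-digit constant for size is possible in the worst case as well.

\begin{theorem}\label{thm:size}
For all sufficiently large $n$, Polar Sort is an $n$-input sorting network with fewer than $7.5\,n\log n$ comparators. It can be constructed deterministically in time polynomial in $n$.
\end{theorem}

Like Zig-zag Sort, this network is sequential. A different arrangement of its parts gives a parallel one.

\begin{theorem}\label{thm:depth}
For all sufficiently large $n$, there is an $n$-input sorting network of depth less than $72\log n$.
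\end{theorem}

Both theorems are asymptotic. They apply only to enormous values of $n$, and we do not determine the optimal constants.

Our starting point is that a butterfly tournament \emph{polarizes} a random binary input. Wires with the same record of wins and losses tend to be nearly all 0's or nearly all 1's. The underlying recursion is that of Ar\i kan's polar codes on the erasure channel~\cite{arikan,hau}. An adversary can change \emph{which} groups of wires get the 1's, so the tournament need not rank a worst-case input well. Our main new step is to show that, if the pairings are random, no input can prevent polarization itself. A polarized group is in effect many copies of one bit, and with many copies we can simulate independent samples and use an average-case network.

Several other ingredients are borrowed. Collecting stray elements in a small set of wires, which is then treated at greater expense, follows Paterson~\cite{paterson} and Pippenger~\cite{pippenger}. Our double recursive call resembles the one in Goodrich's attenuator~\cite{goodrich}. Sampling by expander walks is standard~\cite{hlw}, and Theorem~\ref{thm:depth} uses a tree of bags in the manner of~\cite{aks,chvatal,paterson,seiferas}.

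\section{The Polar Sort Algorithm}
We allow a network to list its outputs in any fixed order, since a sorting network of this kind can be put in standard form with the same size and depth~\cite[Exercise 5.3.4--16]{knuth}. We may also pad an array with copies of $+\infty$. These follow fixed routes, so they can be deleted afterwards, along with the comparators they meet.

By the 0-1 principle~\cite{knuth}, it suffices to sort binary arrays. On these, a comparator network is monotone and preserves the number of 1's. Flipping one input therefore flips exactly one output, so \emph{a network never increases Hamming distance}. We call this the \emph{Lipschitz property}. The \emph{density} of a binary array is its fraction of 1's. We measure progress in two ways.
\begin{itemize}
\item The \emph{disorder} of a binary array is its Hamming distance to a nearest sorted array, $0^\theta1^{n-\theta}$. We call $\theta$ a \emph{cut}. Appending 1's or passing to a subsequence does not increase disorder.
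\item Suppose the wires are partitioned into equal-sized sets, called \emph{cables}. An array is \emph{pure} if it is constant on each cable, and its \emph{impurity} is its distance to a nearest pure array. We \emph{round} an array to such a pure array by taking the majority in each cable. Rounding at most doubles the number of 1's, and likewise of 0's.
\end{itemize}

For a large constant integer, $k$, let
\[
L=\lceil\log k\rceil,\qquad \rho=8L^2/k,\qquad \kappa=k/L^5 .
\]
Polar Sort is shown in Figure~\ref{fig:polar}. Each call to $\textsf{Refine}_k$ divides a bound on the disorder by $\kappa$, using two subroutines on blocks of the array. \textsf{Extract} divides a block into a small \emph{fringe}, which collects stray elements, and a collection of nearly pure cables. \textsf{Rank} approximately sorts any pure array. The constant $M=M(k)$ comes from Lemma~\ref{lem:extract}. The constant $k_0$ is a large absolute constant, $\kappa_0$ is the corresponding value of $\kappa$, and $k$ is chosen much larger than $k_0$.

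\begin{figure}[hbt!]
\textbf{Algorithm} \textsf{PolarSort}$(A)$:
\begin{algorithmic}[1]
\FOR{$t=n,\ n/\kappa,\ n/\kappa^2,\dots$, ending with the first value below $M$}
\STATE $\textsf{Refine}_k(A,t)$
\ENDFOR
\end{algorithmic}
\medskip
\textbf{Algorithm} $\textsf{Refine}_k(A,t)$, where $A$ has length $n$ and disorder at most $t$:
\begin{algorithmic}[1]
\STATE $t\leftarrow\min(\lfloor t\rfloor,n)$
\IF{$t<M$}
\STATE Make $M$ bubble passes up $A$, then $M$ down $A$, and \textbf{return}
\ENDIF
\STATE Let $B$ be the least multiple of $M$ with $B\ge\min(n,32L^2t)$
\STATE Pad $A$ to a multiple of $B$, and divide it into consecutive blocks of size $B$
\STATE Apply \textsf{Extract} to each block, and let $Z$ be the concatenation of the fringes
\FOR{$s=200Lt,\ 200Lt/\kappa_0,\ 200Lt/\kappa_0^2,\dots$, as long as $s>t/k$}
\STATE $\textsf{Refine}_{k_0}(Z,s)$
\ENDFOR
\STATE Cut each block's fringe into consecutive cables of the same size as its other cables
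\STATE Apply \textsf{Rank} to each block, and delete the padding
\end{algorithmic}
\caption{\label{fig:polar}\textbf{Polar Sort.} Almost all the comparators belong to \textsf{Extract} and \textsf{Rank}.}
\end{figure}

\section{Polarizers, Sieves, and Rankers}
Let $h(u)=-u\ln u-(1-u)\ln(1-u)$, and let $\lambda=2^{-1/11.41}$. We call the network in the following theorem a \emph{polarizer}. The proof is in Appendix~\ref{app:polar}.

\begin{theorem}[Polarization]\label{thm:polar}
Let $d\ge1$ and $\eta>0$. For every sufficiently large multiple, $M$, of $2^d$, there is a network of depth $d$ on $M$ wires, with its outputs partitioned into $2^d$ cables, such that every input of density $u$ produces impurity at most
\[
M\bigl(\lambda^d(2h(u))^{0.9}+\eta\bigr).
\]
\end{theorem}

To process pure arrays we use expanders. For every $\mu>0$ there is a degree $D$ such that, for every $N$, one can construct in polynomial time a $D$-regular multigraph on $N$ vertices whose nontrivial normalized eigenvalues are at most $\mu$ in absolute value (e.g., see~\cite[Chapter 21]{ab}).

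\begin{lemma}[Sampling Lemma]\label{lem:sample}
For all $g$ and $\eta>0$ there is a $Q$ with the following property. For every $N$, one can construct in polynomial time a list of $g$-tuples over $\{1,\dots,N\}$ in which each index occurs exactly $Q$ times. If $z\in\{0,1\}^N$ has density $u$, then the $g$ bits of $z$ selected by a random tuple satisfy:
\begin{enumerate}
\item Their distribution is within total variation distance $\eta$ of that of independent bits of mean $u$.
\item Any $s\ge1$ specified bits are all 1 with probability at most $u(u+\eta)^{s-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
List all $g$-vertex walks in an expander with $\mu=\eta/(g2^g)$, so that $Q=gD^{g-1}$. Let $W$ be the walk matrix, and let $P_0,P_1$ project onto the 0's and 1's of $z$. A pattern $w$ has probability $\mathbf 1^TP_{w_1}WP_{w_2}\cdots WP_{w_g}\mathbf 1/N$. Replacing the factors $W$, one at a time, by the averaging matrix changes this by at most $g\mu$, which gives the first claim. The second follows from $\|P_1W^jP_1\|\le u+\mu$, for $j\ge1$, and $\|P_1\mathbf 1\|^2=uN$.
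\end{proof}

Given $N$ cables whose size is divisible by $Q$, we \emph{spread} a $g$-input network over them as follows. Cut each cable into $Q$ thinner cables, and give one to each occurrence of its index in the list. For each tuple and each $i$, run a copy of the network on the $i$th wires of the tuple's $g$ thin cables. Spreading preserves depth and size per wire. On a pure input, the copies see the distribution in Lemma~\ref{lem:sample}, and the output is pure with respect to the thin cables.

\begin{lemma}[Sieve Lemma]\label{lem:sieve}
For large $k$, there is a $Q=Q(k)$ such that any collection of cables of size divisible by $Q$ admits a network, called a \emph{sieve}, with $O(\log^2L)$ comparators per wire and the following properties. A $2/L$ fraction of its outputs form a fringe, and the rest form cables that are $Q$ times thinner than the input cables. On a pure input these cables are pure. If, moreover, the input has $e$ 1's and density at most $1/L^2$, then at most $e/k$ 1's end outside the fringe. The same holds for 0's.
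\end{lemma}
\begin{proof}
Spread Batcher's sorter on $L^2$ inputs, with $\eta=1/L^2$, and let the fringe consist of the first $L$ and last $L$ outputs of every copy. A copy leaves a 1 outside the fringe only if it receives more than $L$ 1's. At density $u\le1/L^2$, this has probability at most
\[
\binom{L^2}{L+1}u\,(2/L^2)^L\le uL^2(6/L)^L\le u/k. \qedhere
\]
\end{proof}

\begin{lemma}[Ranking Lemma]\label{lem:rank}
In each case below there is a $Q$, depending only on the stated parameters, such that the network exists for any collection of cables of size divisible by $Q$, with $m$ wires in all.
\begin{enumerate}
\item For large $k$, a network, \textsf{Rank}, of size at most $1.7944\,m\log(2k)$ maps every pure array to one of disorder $O(mL/k)$.
\item For $d\ge1$ and $\eta>0$, a network of depth $d$ maps every pure array of density $u$ to one of disorder at most $m\bigl(2\cdot2^{-d/4.425}(u(1-u))^{2/3}+\eta\bigr)$.
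\end{enumerate}
\end{lemma}
\begin{proof}
We spread a tournament. Its wires are grouped into classes indexed by binary words, and the inputs form the class of the empty word. To \emph{split} class $p$, pair up its wires and compare each pair. The minima form class $p0$ and the maxima form class $p1$. Thus class $p$ holds a $2^{-|p|}$ fraction of the wires, which we call its weight. The wires of a class depend on disjoint sets of inputs. So, for independent input bits of mean $u$, each wire of class $p$ is 1 with probability $Z_p(u)$, where
\[
Z_\emptyset=u,\qquad Z_{p0}=Z_p^2,\qquad Z_{p1}=2Z_p-Z_p^2 .
\]
Each $Z_p$ is a distribution function on $[0,1]$. Let $z_p$ be its density. In the spread network, we list the outputs class by class.

For the first claim, stop splitting $p$ when $\max z_p\ge k$ or $|p|=\lceil4k\log(2k)\rceil$. We have $z_{p0}=2Z_pz_p$ and $z_{p1}=2(1-Z_p)z_p$. Hence $z_p\le2k$ at every leaf, and the weighted average of the leaf densities is $1$. Put $K_p=\int z_p\ln z_p$. Then
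\[
\frac{K_{p0}+K_{p1}}2-K_p=\int_0^1\bigl(y\ln(2y)+(1-y)\ln(2-2y)\bigr)\,dy=\ln2-\frac12 .
\]
Since $K_p\le\ln(2k)$ at the leaves, the mean leaf depth is at most $\ln(2k)/(\ln2-1/2)$. The size per wire is half of this, which gives the size bound. By Markov's inequality, the leaves with $\max z_p<k$ have total weight at most $1/k$.

The distribution function and survival function of a log-concave density are log-concave~\cite{bb}, so every $z_p$ is log-concave by induction. Consider a leaf whose density has maximum $P\ge k$, attained at its mode. At distance $2/P$ from the mode, the density is at most $P/2$. At distance $y\ge2/P$ it is therefore at most $P2^{-yP/2}$. So each tail beyond distance $\Delta=2L/k$ has mass at most $3/k$.

List the leaves by decreasing mode, and compare the output with the sorted array that is 1 exactly on the leaves with mode below $u$. Among the leaves with $\max z_p\ge k$, one whose mode is at least $\Delta$ from $u$ disagrees with probability at most $3/k$. Each of the others has at least half its mass in $[u-2\Delta,u+2\Delta]$, so together they have weight at most $8\Delta$. Spreading with $\eta=1/k$ now gives disorder $O(mL/k)$.

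For the second claim, split every class to depth $d$. One split multiplies the average of $(Z(1-Z))^{2/3}$ by
\[
\frac{(Z(1+Z))^{2/3}+((1-Z)(2-Z))^{2/3}}2\le\frac{((1+Z)^2+(2-Z)^2)^{1/3}}2\le\frac{5^{1/3}}2\le2^{-1/4.425},
\]
by H\"older's inequality. List the leaves by decreasing median. Those with $Z_p(u)>1/2$ then form a suffix, and it remains to use $\min(Z,1-Z)\le2(Z(1-Z))^{2/3}$.
\end{proof}

Finally, we need to turn absolute error bounds into relative ones. The argument is the usual one for discarding a non-expanding set from a graph.

\begin{lemma}[Pruning Lemma]\label{lem:prune}
Let $V$ be a set of outputs of a network, and let $s,\sigma>0$. Suppose every input with at most $2s$ 1's puts at most $\sigma s$ 1's on $V$. Then there is a $U\subseteq V$, with $|U|\le\sigma s$, such that every input with $e\le s$ 1's puts at most $\sigma e$ 1's on $V\setminus U$. The same holds for 0's.
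\end{lemma}
\begin{proof}
Call $(S,U)$ \emph{bad} if $|S|\le2s$, the input that is 1 exactly on $S$ puts 1's on all of $U\subseteq V$, and $|U|\ge\sigma|S|$. The empty pair is bad. Choose a bad pair with $|U|$ maximum. Then $|U|\le\sigma s$, so $|S|\le s$. If a set $S'$, with $|S'|\le s$, put 1's on a set $U'\subseteq V\setminus U$ with $|U'|>\sigma|S'|$, then $(S\cup S',U\cup U')$ would be bad by monotonicity, a contradiction.
\end{proof}

\section{An Analysis of Polar Sort}
In this section, the constants in $O(\cdot)$ do not depend on $k$ unless we write $O_k(\cdot)$.

\subsection{Constructing the \textsf{Extract} Method}
\begin{lemma}[Extraction Lemma]\label{lem:extract}
For large $k$, there is an $M$ such that, for every multiple, $B$, of $M$, one can construct in polynomial time a network, \textsf{Extract}, on $B$ wires with $(5.705\log k+O(\log^2L))B$ comparators. Its outputs consist of a fringe of size $f$, with $B/L\le f\le5B/L$, and cables of a size $\ell\le M/k$ that divides $f$ and is admissible for \textsf{Rank}. Moreover:
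\begin{enumerate}
\item On every input, the cables have impurity at most $\rho B$.
\item If the input has $e\le B/(4L^2)$ 1's, then at most $2\rho e$ of them end outside the fringe. The same holds for 0's.
\end{enumerate}
\end{lemma}
\begin{proof}
We first build a network on $M$ wires. Take a polarizer with $d=\lceil11.41\log(4k)\rceil$ and $\eta=1/(2k)$, so that its output always has impurity at most $M/k$, and follow it by a sieve. We choose $M$ last, so we may assume all the divisibility that we need.

By the Lipschitz property, the cables leaving the sieve have impurity at most $M/k$. If the input has at most $M/(2L^2)$ 1's, then the rounded output of the polarizer has density at most $1/L^2$. In that case at most $2M/k$ 1's end outside the fringe. Apply the Pruning Lemma, with $s=M/(4L^2)$ and $\sigma=\rho$, for 1's and for 0's. Add the at most $4M/k$ pruned wires to the fringe. Cut what remains of each cable into cables $k$ times thinner, and add the at most $M/k$ leftover wires to the fringe as well.

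If the input has $e$ 1's, the resulting cables have impurity at most
\begin{equation}\label{eq:relative}
\rho\min(e,M-e).
\end{equation}
Indeed, if this minimum count is at most $M/(4L^2)$, the bound follows from pruning, and otherwise it exceeds $M/k$. This network has constant size, so it can be found by exhaustive search.

\textsf{Extract} runs $B/M$ copies of this network side by side and then applies one sieve to all their cables. Its fringe is the union of all the fringes, and the claims about sizes are immediate. Summing \eqref{eq:relative} shows that, on an input with $e$ 1's, the array entering the last sieve has impurity at most $\rho\min(e,B-e)$. This gives the first property. If $e\le B/(4L^2)$, the rounding of that array has at most $2e$ 1's on at least $B/2$ wires, so its density is at most $1/L^2$. Hence at most $2e/k+\rho e\le2\rho e$ 1's end outside the fringe.
\end{proof}

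\subsection{The Correctness of \textsf{Refine}}
We take $k_0$ large enough that the asymptotic estimates in this section hold for all $k\ge k_0$.

\begin{lemma}[Refinement Lemma]\label{lem:refine}
If $A$ has disorder at most $t$, then $\textsf{Refine}_k(A,t)$ leaves it with disorder at most $t/\kappa$. If $t<M$, it sorts $A$.
\end{lemma}
\begin{proof}
An upward bubble pass moves the first 1 of a binary array to the end, and a downward pass moves the last 0 to the front. This settles the case $t<M$. Otherwise $M\le t\le n$, so $B\le\min(33L^2t,2n)$, and we use induction on $n$.

Fix a cut witnessing the disorder, and let block $b$ contain it. The blocks before $b$ have at most $t$ 1's in total, and those after $b$ have at most $t$ 0's. So $Z$ has disorder at most $t+f\le200Lt$. Since $|Z|\le15n/L<n$, the recursive calls bring $Z$ within distance $t/k$ of a sorted array, $Z^*$. Let $c$ be a block whose fringe contains the cut of $Z^*$.

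\textbf{Claim:} \textit{The blocks before $c$ now have $O(\rho t)$ 1's in total, and the blocks after $c$ have $O(\rho t)$ 0's.}

This is vacuous if there is only one block, so assume $B\ge32L^2t$, whence $f\ge32Lt$. The fringes contribute at most $t/k$ to either count. By Lemma~\ref{lem:extract}, the cables of the blocks before $b$ hold at most $2\rho t$ 1's, and the cables of the blocks after $b$ hold at most $2\rho t$ 0's. There are three cases.
\begin{enumerate}
\item Block $b$ initially has at least $8t$ 1's and at least $8t$ 0's. If we kept exactly $8t$ of its 1's, \textsf{Extract} would put at least $4t$ of them in the fringe. By monotonicity, the actual fringe gets at least $4t$ 1's, and likewise at least $4t$ 0's. So the number of 0's in $Z$ lies between $(b-1)f+3t$ and $bf-3t$, and $c=b$.
\item Block $b$ initially has fewer than $8t$ 0's. Then its cables get at most $16\rho t$ 0's. The number of 0's in $Z$ is within $9t$ of $(b-1)f$, so $c$ is $b-1$ or $b$. The claim holds either way.
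\item Block $b$ initially has fewer than $8t$ 1's. This is symmetric to the previous case.
\end{enumerate}

\textsf{Rank} preserves the number of 1's in each block, so the claim remains true after the last step. Block $c$ enters \textsf{Rank} with impurity at most $\rho B+t/k+\ell$, since $Z^*$ is constant on all but one cable. By Lemma~\ref{lem:rank} and the Lipschitz property, it leaves with disorder $O(\rho B)$. The whole array thus has disorder $O(L^4t/k)$, which is at most $t/\kappa$.
\end{proof}

\subsection{Counting the Comparators}
\begin{proof}[Proof of Theorem~\ref{thm:size}]
Correctness follows from Lemma~\ref{lem:refine}. Polynomial-time constructibility follows from Lemmas~\ref{lem:sample} and~\ref{lem:extract}.

Consider $\textsf{Refine}_{k_0}$ first. It uses $O(n)$ comparators of its own. It makes at most two recursive calls, as $\kappa_0^2\ge200\lceil\log k_0\rceil k_0$, and each is on at most $n/4$ wires. Its size is therefore at most $Cn$, for an absolute constant $C$ and all $t$.

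Now consider $\textsf{Refine}_k$, with $t\ge M$. It makes $O(L)$ calls to $\textsf{Refine}_{k_0}$, each on at most $5(n+B)/L$ wires, at a total cost of $O(n+B)$. Adding \textsf{Extract} and \textsf{Rank}, its size is at most
\[
\bigl(7.4994\log k+O(\log^2L)\bigr)(n+B).
\]
Polar Sort makes at most $1+\log n/\log\kappa$ such calls, whose values of $B$ sum to $O(L^2n)$, and one last call of size at most $2Mn$. Its total size is at most
\[
\frac{7.4994\log k+O(\log^2L)}{\log k-5\log L}\;n\log n+O_k(n).
\]
For a sufficiently large fixed $k$, the leading coefficient is less than $7.5$.
\end{proof}

\section{Remarks on the Constant Factors}
The constant $7.5$ has two parts. Polarizing costs about $5.7$ comparators per wire for each halving of the disorder, and ranking costs $\ln2/(2\ln2-1)\approx1.79$. Everything else disappears as $k$ grows. This is the difference from the earlier constructions, whose leading constants include the cost of halvers with a small error. The price is a linear term, $O_k(n)$, that is far too large for practical use.

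In Theorem~\ref{thm:depth}, we cannot wait for the fringes to be refined, so all scales are processed at once. Each round must then be more accurate, which accounts for most of the gap between $72$ and $2\cdot7.5$. The details are in Appendix~\ref{app:depth}. That theorem is non-constructive because it applies the Pruning Lemma to networks of unbounded size.

\section{Conclusion}
We have lowered the leading constant in the size of sorting networks to below $7.5$, constructively, and the constant in their depth to below $72$. The natural remaining problem is to find the optimal constants, which lie between $1.12$ and $7.5$ for size and between about $3.27$ and $72$ for depth. We also leave open whether one network can meet both of our bounds.

\appendix
\section{The Proof of Theorem~\ref{thm:polar}, Establishing Worst-Case Polarization}\label{app:polar}
We run the tournament from Lemma~\ref{lem:rank} to depth $d$, on $M$ wires, but split each class by an independent, uniformly random perfect matching. The cables are the classes at depth $d$.

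Fix an input, and let $u_p$ be the density of class $p$. For $|p|<d$, let $a_p$, $q_p$, and $b_p$ be the fractions of its pairs that hold two 1's, one 1, and no 1's. Then
\[
u_p=a_p+q_p/2,\qquad u_{p0}=a_p,\qquad u_{p1}=1-b_p .
\]
Call any family of probability vectors $(a_p,q_p,b_p)$ obeying these relations a \emph{profile}. Define
\[
T_p=-a_p\ln a_p-q_p\ln q_p-b_p\ln b_p,\qquad I_p=2h(u_p)-T_p-q_p\ln2 .
\]
Here $I_p\ge0$ is the mutual information between the two bits of a random, randomly ordered pair. Let $r_p=0$ at the leaves, and otherwise let
\[
r_p=(I_p+r_{p0}+r_{p1})/2 .
\]
Informally, $r_p$ measures how unlikely the behavior of the matchings at and below $p$ is. The first lemma says that the adversary can afford only as much unlikely behavior as it has entropy.

\begin{lemma}[Budget Lemma]\label{lem:budget}
Fix $d$ and $\xi>0$. For large $M$, the matchings can be chosen so that every input satisfies $r_{p0}+r_{p1}\le T_p+\xi$ for all $|p|<d$.
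\end{lemma}
\begin{proof}
Consider a class of $m$ wires with fixed contents of density $u$. A random matching gives the statistics $(a,q,b)$ with probability
\[
\binom{m/2}{am/2,\ qm/2,\ bm/2}2^{qm/2}\Big/\binom m{um}\le(m+1)\exp(-mI/2).
\]
Now fix $p$, and let $m$ be the size of its class. Each of its comparators outputs $00$, $01$, or $11$. So, for given $(a_p,q_p,b_p)$, there are at most $\exp(mT_p/2)$ possible joint contents of classes $p0$ and $p1$. Fix one of these, and fix statistics for all the proper descendants of $p$. Exposing their matchings level by level, we see that these statistics occur with probability at most
\[
(M+1)^{2^d}\exp\bigl(-m(r_{p0}+r_{p1})/2\bigr).
\]
There are only polynomially many choices of statistics. A union bound thus limits the probability of any violation at $p$ to $M^{O(2^d)}\exp(-\xi m/2)$. This tends to $0$, since $m\ge M/2^d$.
\end{proof}

The next lemma is the numerical core of the proof. We drop the subscript $p$ and write
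\[
D=2h(u)-h(a)-h(b)+I .
\]

\begin{lemma}[Entropy Loss Lemma]\label{lem:loss}
Suppose $u\le1/2$. Then
\begin{equation}\label{eq:loss}
D\ \ge\ 2\omega h(a)+\gamma\,(4h(u)-q\ln2),
\end{equation}
where $\omega$ and $\gamma$ are given by a row of Table~\ref{tab:rows} whose range contains $u$.
\end{lemma}

\begin{table}[hbt]
\centering
\begin{tabular}{c|c|c|c|c|c}
row & range of $u$ & $\omega$ & $\gamma$ & $h(u)\le\alpha_0+\alpha_1v$ & $h(a)\le\beta_0+\beta_1a$\\\hline
1 & $[0.25,0.5]$ & $0$ & $0.0654$ & $0.1661+2.1183v$ & not needed\\
2 & $[0.08,0.25]$ & $0.04$ & $0.0485$ & $0.1068+2.4781v$ & $0.0646+2.7081a$\\
3 & $[0.01,0.08]$ & $0.15$ & $0.0182$ & $0.0272+3.6980v$ & $0.0121+4.4108a$\\
4 & $[0,0.01]$ & $0.31$ & $0$ & not needed & not needed
\end{tabular}
\caption{\label{tab:rows}Parameters for Lemma~\ref{lem:loss}, where $v=u(1-u)$.}
\end{table}

\begin{proof}
The case $u=0$ is trivial. Otherwise put $v=u(1-u)$ and $\delta=q/2$. Then $a=u-\delta$, $b=1-u-\delta$, and
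\[
I=a\ln\frac a{u^2}+2\delta\ln\frac\delta v+b\ln\frac b{(1-u)^2}.
\]
With $g(z)=(1+z)\ln(1+z)+(1-z)\ln(1-z)\ge z^2+z^4/6$, we also have
\begin{equation}\label{eq:jensen}
D-I=u\,g\Bigl(\frac\delta u\Bigr)+(1-u)\,g\Bigl(\frac\delta{1-u}\Bigr).
\end{equation}

\textbf{Rows 1--3.} For fixed $u$ and $\delta\ge v$, the left side of \eqref{eq:loss} increases with $\delta$ and the right side decreases. So we may write $\delta=xv$ with $0\le x\le1$.

The function $h(u)$ is concave in $v$, since its derivative, $\ln((1-u)/u)/(1-2u)$, decreases. The bounds on $h(u)$ in Table~\ref{tab:rows} are its tangents at $u=0.3$, $0.15$, and $0.03$, with coefficients rounded up. Likewise, the bounds on $h(a)$ are its tangents at $a=1/16$ and $0.012$. By \eqref{eq:jensen}, it suffices to show that
\[
E(v,x)=I+x^2v+\frac{x^4v(1-3v)}6+2\gamma xv\ln2-4\gamma(\alpha_0+\alpha_1v)-2\omega(\beta_0+\beta_1a)
\]
is nonnegative. Differentiating in $x$ gives
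\[
I_x=v\ln\frac{\delta^2}{ab},\qquad I_{xx}=\frac{2-x}x\cdot\frac v{1-x+x^2v},
\]
and $I=I_x=0$ at $x=1$. As $I_{xx}$ is concave in $v$, so is $I=\int_x^1(y-x)I_{xx}(v,y)\,dy$. Also $a=u-xv$ is convex in $v$. Hence $E$ is concave in $v$, and we need only check the two endpoints of each row.

Since $v\le1/4$, we have $I_{xx}\ge4v/(x(2-x))\ge4v$, so $E_{xx}\ge6v$. For any $x_0$, it follows that
\[
\min_x\frac{E(v,x)}v\ \ge\ \frac{E(v,x_0)}v-\frac1{12}\Bigl(\frac{E_x(v,x_0)}v\Bigr)^2,
\]
where $E_x/v=\ln(\delta^2/(ab))+2x+\frac23x^3(1-3v)+2\gamma\ln2+2\omega\beta_1$. The six checks, rounded to the digits shown, are as follows.
\begin{center}
\begin{tabular}{c|cc|cc|cc}
row & 1 & 1 & 2 & 2 & 3 & 3\\\hline
$u$ & $0.5$ & $0.25$ & $0.25$ & $0.08$ & $0.08$ & $0.01$\\
$x_0$ & $2/3$ & $2/3$ & $2/3$ & $0.75$ & $0.62$ & $0.82$\\
$E/v$ & $0.0117$ & $0.0061$ & $0.0131$ & $0.0261$ & $0.0342$ & $0.0914$\\
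$E_x/v$ & $0.087$ & $-0.099$ & $0.094$ & $0.052$ & $0.043$ & $0.011$
\end{tabular}
\end{center}
In each column $E/v>0.006$, while $(E_x/v)^2/12<0.001$.

\textbf{Row 4.} Write $a=yu$, with $0\le y\le1$. By \eqref{eq:jensen}, $D-I\ge u\,g(1-y)+\delta^2$. We also use
\[
\ln\frac\delta v\ge\ln(1-y)+u,\qquad b\ln\frac b{(1-u)^2}\ge b-(1-u)^2=a-u^2,\qquad h(a)\le a(1-\ln a).
\]
The terms in $u^2$ add up to $u^2(2-4y+y^2)\ge-u^2y$. Therefore
\[
\frac{D-0.62h(a)}u\ge(2-y)\ln(2-y)+2(1-y)\ln(1-y)+2.62\,y\ln y+y\Bigl(0.38\ln\frac1u+0.38-u\Bigr).
\]
For $u\le0.01$, the last parenthesis exceeds $2.119$. Replace it by $2.119$, and call the result $G(y)$. Then $G(0.4)>0.026$, $|G'(0.4)|<0.12$, and $G''\ge2/(1-y)+2/y\ge8$. So $G\ge0.026-0.12^2/16>0$.
\end{proof}

The potential of a class combines its entropy with the amount that the adversary spends on it from then on:
\[
Y_p=h(u_p)+r_p .
\]
We raise it to a power less than $1$ in order to record progress in very sparse classes, where the 1's are concentrated in one child but little entropy is lost.

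\begin{lemma}[Contraction Lemma]\label{lem:contract}
If a profile satisfies $r_{p0}+r_{p1}\le T_p$ for all $|p|<d$, then, for all such $p$,
\[
\bigl(Y_{p0}^{0.9}+Y_{p1}^{0.9}\bigr)/2\le\lambda\,Y_p^{0.9}.
\]
\end{lemma}
\begin{proof}
The hypothesis gives $2r_p\le I_p+T_p=2h(u_p)-q_p\ln2$. So $2Y_p\le4h(u_p)-q_p\ln2$ at internal classes, and $Y_p\le2h(u_p)$ at all classes.

By the symmetry between 0's and 1's, assume $u_p\le1/2$, and drop the subscript $p$. By definition, $Y_0+Y_1=2Y-D$. Since $Y_0\le2h(a)$, Lemma~\ref{lem:loss} gives
\[
(1+\omega)Y_0+Y_1\le2(1-\gamma)Y .
\]
By H\"older's inequality,
\[
\frac{Y_0^{0.9}+Y_1^{0.9}}2\le Y^{0.9}\left(\frac{(1-\gamma)^9\bigl(1+(1+\omega)^{-9}\bigr)}2\right)^{0.1}.
\]
In the four rows of Table~\ref{tab:rows}, the numerator inside the parentheses rounds to $1.0881$, $1.0884$, $1.0886$, and $1.0880$. Each is less than $1.089$, and $(1.089/2)^{0.1}<\lambda$.
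\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polar}]
We have $\min(u,1-u)\le h(u)^{0.9}$. So every profile satisfying the hypothesis of Lemma~\ref{lem:contract} has
\[
2^{-d}\sum_{|p|=d}\min(u_p,1-u_p)\le\lambda^dY_\emptyset^{0.9}\le\lambda^d(2h(u_\emptyset))^{0.9}.
\]
For fixed $d$, the profiles form a compact set, and all these quantities are continuous on it. Hence there is a $\xi>0$ such that the outer inequality holds, up to an additive $\eta$, whenever $r_{p0}+r_{p1}\le T_p+\xi$ for all $|p|<d$. Apply Lemma~\ref{lem:budget} with this $\xi$. The left side is the impurity divided by $M$.
\end{proof}

\section{The Proof of Theorem~\ref{thm:depth}, Establishing the Depth Bound}\label{app:depth}
Let $\epsilon=2^{-10}$, and let $R$ be a large constant power of $2$. We first build the network used in each bag. We then use a tree of bags to reduce the disorder to a small power of $n$, and finish with a separate network.

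\begin{lemma}[Separator Lemma]\label{lem:sep}
There is an $M=M(R)$ with the following property. Let $m$ be a multiple of $M$, and let $w$ and $F$ be integers, with $F$ even, $m\le2R^2w$, and $4M\le F\le w\le32R^2F$. Then there is a network on $m$ wires, of depth $45.55\log R+O(1)$, such that:
\begin{enumerate}
\item An input of disorder at most $3w$ gives an output of disorder at most $\epsilon w/R^2$.
\item If the input has $e\le F/8$ 1's, then at most $\epsilon e/R^2$ of them end outside the first $F$ and last $F$ outputs. The same holds for 0's.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\zeta$ be a small absolute constant, and let $\eta=\zeta/R^6$. Apply polarizers of depth $\lceil11.41\log(R^{2.44}/\zeta)\rceil$ to consecutive groups of $M$ wires. Follow them by the second network of Lemma~\ref{lem:rank}, with depth $\lceil4.425\log(R^4/\zeta)\rceil$. The total depth is as claimed.

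Suppose the input has disorder at most $z$, where $z\ge F/4$. Then $z\ge M$ and $m\le256R^4z$. The minority counts of the groups sum to at most $z+M\le2z$. Using $h(u)^{0.9}=O(u^{0.89})$ and Jensen's inequality, the polarizers leave impurity
\[
O\bigl(\zeta R^{-2.44}z\,(m/z)^{0.11}+\eta m\bigr)=O(\zeta z/R^2).
\]
If the rounded array has density $u$, the output therefore has disorder
\[
O\bigl(\zeta z/R^2+\zeta m\,(u(1-u))^{2/3}/R^4\bigr).
\]
For $z=3w$, this is $O(\zeta w/R^2)$. If $m\le2F$, the second property is vacuous and we are done.

Otherwise, consider an input with at most $F/4$ 1's, and take $z=F/4$. Then $u\le2z/m$, so the output has disorder $O(\zeta F/R^2)$. In particular, only $O(\zeta F/R^2)$ 1's end outside the last $F/2$ outputs. The symmetric statement holds for 0's. Apply the Pruning Lemma to both, with $s=F/8$, and move the $O(\zeta F/R^2)$ pruned wires to the end of the output order. This adds $O(\zeta w/R^2)$ to the disorder. Both properties follow if $\zeta$ is small enough.
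\end{proof}

\subsection{The Tree of Bags}
Pad the input so that $n=MR^{2H}$. For $0\le j\le H$, divide the wires into consecutive \emph{level-$j$ intervals} of length $s_j=n/R^{2j}$. For a time $\tau\ge0$ and $j\ge-1$, define
\[
f_j(\tau)=16^j\max\bigl(MR^2,\ nR^{\,j+1-\tau}\bigr).
\]
Then
\begin{equation}\label{eq:f}
f_j(\tau+1)=16f_{j-1}(\tau),\qquad f_j(\tau)/R\le f_j(\tau+1)\le f_j(\tau).
\end{equation}
For $1\le j\le H$, let $\cM_j(\tau)$ consist of the first $f_j(\tau)$ and last $f_j(\tau)$ wires of every level-$j$ interval. This is every wire if $j\ge H-1$. Let $\cM_j$ be empty for $j\le0$ and contain every wire for $j>H$. These sets increase with $j$.

The \emph{level} of a wire at time $\tau$ is the least $j\ge0$, with $j\equiv\tau\pmod2$, such that the wire is in $\cM_{j+1}(\tau)$. The wires of level $j$ in one level-$j$ interval form a \emph{bag}. Its size is a multiple of $M$ and is at most $2R^2f_{j+1}(\tau)$. In \emph{round} $\tau$, which takes us from time $\tau$ to time $\tau+1$, we apply a separator to every bag, writing its outputs to the bag's wires in order. At level $j$ we use
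\[
w=f_{j+1}(\tau),\qquad F=8f_{j-1}(\tau).
\]
By \eqref{eq:f}, these are admissible, and each wire's level changes by exactly $1$ per round. For $j\ge1$, the first $F$ and last $F$ wires of a bag move to level $j-1$. This is because $\cM_{j-1}(\tau)$ removes at most $f_{j-1}(\tau)$ wires from each end of the interval, and $F+f_{j-1}(\tau)\le f_j(\tau+1)$.

Fix an input permutation. For a threshold $\theta$, regard the $\theta$ smallest keys as 0's and the others as 1's. An \emph{error} is a 1 in the first $\theta$ wires or a 0 in the remaining wires. These two kinds are equally numerous. Let $\err_\tau(\theta)$ count all the errors at time $\tau$. Put $\Lambda=16R$, and define
\[
\Phi^i_\tau(\theta)=\sum_{\text{errors}}\Lambda^{\max(\text{level}-i,\,0)}\ \ge\ \err_\tau(\theta).
\]

\begin{lemma}[Invariant Lemma]\label{lem:inv}
Let $1\le i\le H$, and let $\theta$ be a multiple of $s_i$.
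\begin{enumerate}
\item[(a)] If $\tau\equiv i\pmod2$, then $\Phi^i_\tau(\theta)\le f_{i-1}(\tau)$.
\item[(b)] Otherwise, $\err_\tau(\theta)\le f_i(\tau)/8$.
\end{enumerate}
\end{lemma}
\begin{proof}
At times $0$ and $1$, every wire has level at most $1$ and $f_0(\tau)\ge n$, so both statements hold. We use induction on time, beginning with an observation about one round.

Suppose (b) holds at time $\tau$. Consider a level-$j$ bag and an \emph{arbitrary} threshold, and apply (b) to the two multiples of $s_{j+1}$ that enclose this threshold. The bag has at most $2f_{j+1}(\tau)$ wires between them, so its contents have disorder at most $3f_{j+1}(\tau)$. Its output therefore has disorder at most $\epsilon f_{j+1}(\tau)/R^2$. If the bag initially has $e_1$ and $e_0$ errors of the two kinds, then sorting it exactly would leave $|e_1-e_0|$ errors. So the round leaves at most
\begin{equation}\label{eq:bag}
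|e_1-e_0|+2\epsilon f_{j+1}(\tau)/R^2
\end{equation}
errors in the bag. A bag lying on one side of the threshold simply keeps its number of errors, and at most one bag per level has wires on both sides.

Now let $\tau\equiv i$, and assume the lemma through time $\tau$. Only bags of level at most $i-2$ can straddle $\theta$ in round $\tau$. So \eqref{eq:bag} gives
\[
\err_{\tau+1}(\theta)\le(1+4\epsilon/R^2)f_{i-1}(\tau)\le f_i(\tau+1)/8,
\]
which is (b) at time $\tau+1$.

Next assume the lemma through time $\tau+1$, and let $g=f_{i-1}(\tau+2)$. We must show that $\Phi^i_{\tau+2}(\theta)\le g$. We know that $\Phi^i_\tau(\theta)\le f_{i-1}(\tau)\le R^2g$.

\textbf{Deep errors.} Call an error \emph{deep} if its level is at least $i$. In round $\tau$, a bag of level $j\ge i$ lies on one side of $\theta$ and has at most $f_{i-1}(\tau)\le F/8$ errors. By Lemma~\ref{lem:sep}, all but an $\epsilon/R^2$ fraction of them move to level $j-1$. Their total weight, counted as $\sum\Lambda^{\text{level}-i}$, is thus multiplied by at most
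\[
1/\Lambda+\epsilon\Lambda/R^2\le2/\Lambda .
\]
Every deep error at time $\tau+1$ arises in this way and has level at least $i+1$. So there are at most $2R^2g/\Lambda^2=g/128$ of them. This is at most $F/8$ for every bag of level at least $i+1$ in round $\tau+1$, so the same contraction applies again. These bags contribute at most $4R^2g/\Lambda^2=g/64$ to $\Phi^i_{\tau+2}(\theta)$.

\textbf{The other errors.} The errors that leave bags of level at most $i-1$ in round $\tau+1$ each contribute $1$. Let $J$ be a level-$(i-1)$ interval that contains or borders the cut at $\theta$. Let $W$ count the errors outside $J$'s bag at time $\tau+1$. They are of three types.
\begin{itemize}
\item Deep errors, of which there are at most $g/128$.
\item Errors outside $J$. Each is also an error for the threshold at one end of $J$. By (a) for level $i-1$, there are at most $2f_{i-2}(\tau+1)=g/8$ of them. If $i=1$, there are none.
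\item Errors in $J\cap\cM_{i-2}(\tau+1)$, of which there are at most $2f_{i-2}(\tau+1)=g/8$.
\end{itemize}
The two kinds of errors balance overall, so $|e_1-e_0|\le W$ in $J$'s bag. The other bags start with at most $W$ errors in total. By \eqref{eq:bag}, the bags of level at most $i-1$ therefore end the round with at most
\[
2W+4\epsilon f_i(\tau+1)/R^2\le2W+64\epsilon g
\]
errors. Altogether,
\[
\Phi^i_{\tau+2}(\theta)\le\frac g{64}+2\Bigl(\frac g{128}+\frac g4\Bigr)+\frac g{16}<g.\qedhere
\]
\end{proof}

\subsection{Removing the Last Errors}
The last step uses a weight argument from the theory of selection networks~\cite{alekseev,yao}.

\begin{lemma}[Cleanup Lemma]\label{lem:clean}
There is a $\gamma>0$ such that, for all large $n$, some network of depth at most $3.1\log n$ sorts every binary array of length $n$ and disorder at most $n^\gamma$.
\end{lemma}
\begin{proof}
Consider $N$ wires and disorder at most $t$, where $\log t$ is a sufficiently small fraction of $\log N$. Let $s=\lceil(\log N)/2\rceil$, pad the array, and divide it into blocks of $2^s$ wires with $s$-bit addresses. In each block, and for each bit in turn, compare the wires whose addresses differ in just that bit, sending the minimum to the smaller address. These comparators fix every sorted array, so the disorder remains at most $t$.

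The two inputs of each comparator depend on disjoint sets of wires. By induction, an output whose address has $z$ zero bits is 1 only if its block has at least $2^z$ 1's. The symmetric statement holds for 0's. Let the fringe consist of the addresses with at most $\log t$ zero bits or at most $\log t$ one bits. Outside the fringe, the blocks before the one containing the cut are then all 0's, and the blocks after it are all 1's. The fringes have at most $N^{0.51}$ wires in total.

In parallel, recursively sort the concatenated fringes and the non-fringe part of each block. Each of these has at most $N^{0.51}$ wires and disorder at most $t$. The non-fringe parts now form one sorted list, which we merge with the fringe list in depth $\log N+O(1)$~\cite{batcher}. One step of the recursion thus costs depth $1.5\log N+O(1)$.

After $r$ steps, use the AKS network~\cite{aks}. The total depth is at most
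\[
\bigl(1.5/0.49+O(0.51^r)\bigr)\log n+O(r).
\]
Choose the constant $r$ so that this is below $3.1\log n$. Then choose $\gamma$ small enough for all $r$ steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
Run $3H$ rounds. By Lemma~\ref{lem:inv} with $i=H$, every multiple, $\theta$, of $M$ then satisfies
\[
\err_{3H}(\theta)\le f_{H-1}(3H)=16^{H-1}MR^2 .
\]
Every threshold is within $M$ of such a multiple, so every binary input is left with disorder $O_R(n^{2/\log R})$. For large $R$, Lemma~\ref{lem:clean} completes the sort. Since $H\le\log n/(2\log R)$, the total depth is at most
\[
\bigl(1.5\cdot45.55+3.1+O(1/\log R)\bigr)\log n .
\]
For a large constant $R$, this is less than $71.5\log n$. The initial padding changes $\log n$ by only a constant, so the theorem follows.
\end{proof}

\end{document}
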